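\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\db}{\bar\partial}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\adj}{\operatorname{adj}}

\begin{document}

\title{\large\bf Sharp Decay Rates in the Soliton Resolution for the Fourth-order Nonlinear Schr\"odinger Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
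\maketitle

\begin{abstract}
We prove a quantitative soliton resolution for the integrable fourth-order nonlinear Schr\"odinger equation on the line, and for every other flow of the focusing NLS hierarchy, for all data with $u_0\in H^1$ and $xu_0\in L^2$. Multiple eigenvalues, infinitely many eigenvalues and arbitrary spectral singularities are allowed. The decay rate of the radiation is read off from the perturbation determinant near the real axis. Up to logarithms it is never slower than $t^{-1/5}$ for the fourth-order equation and $t^{-1/3}$ for the cubic NLS, and both exponents are attained by Schwartz data. The main tool is a Wronskian inequality which compares the Jost solutions at two distant points of space-time.
\end{abstract}

\section{Introduction}

We study the large time behavior of solutions to the fourth-order nonlinear Schr\"odinger equation (4NLS)
\begin{equation}\label{4NLS}
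\left\{\begin{array}{l}
iu_t+\mathcal N(u)=0,\qquad u(0,x)=u_0(x),\qquad (t,x)\in\R\times\R,\\[2pt]
\mathcal N(u)=u_{xxxx}+8|u|^2u_{xx}+2u^2\bar u_{xx}+6\bar uu_x^2+4|u_x|^2u+6|u|^4u .
\end{array}\right.
\end{equation}
Its combination with the cubic NLS,
\begin{equation}\label{LPD}
iu_t+u_{xx}+2|u|^2u+\gamma\mathcal N(u)=0,
\end{equation}
is a model for optical pulses, vortex filaments and spin chains; see the references in \cite{CLW}.

Both equations belong to the focusing NLS hierarchy \cite{ZS,AKNS}. A flow of this hierarchy is labelled by a real polynomial $\Omega$ of degree $n\geq2$. It is the compatibility condition of
\begin{equation}\label{Lax}
\psi_x=(-iz\sigma_3+Q_u)\psi,\quad \psi_t=V\psi,\qquad
\sigma_3=\begin{bmatrix}1&0\\0&-1\end{bmatrix},\quad Q_u=\begin{bmatrix}0&u\\-\bar u&0\end{bmatrix}.
\end{equation}
Here $V$ is a trace-free matrix whose entries are polynomials in $z$, $u$, $\bar u$ and the $x$-derivatives of $u,\bar u$. It is skew-Hermitian for real $z$, and $V=-i\Omega(z)\sigma_3$ when $u=0$. The choices $\Omega=2z^2$, $4z^3$, $-8z^4$ and $2z^2-8\gamma z^4$ give the cubic NLS, the complex mKdV, \eqref{4NLS} and \eqref{LPD}. Let $\nu-2$ be the largest multiplicity of a real zero of $\Omega''$, with $\nu=2$ if there is none. Localized solutions of the linearized equation decay like $t^{-1/\nu}$. We have $\nu=2,3,4$ for NLS, mKdV and \eqref{4NLS} respectively.

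The local theory of \eqref{LPD} was developed by Segata \cite{Se} and Huo and Jia \cite{HJ}, and Adams \cite{Ad} treated the higher even flows. Chen, Lu and Wang \cite{CLW} proved that \eqref{4NLS} is globally well-posed in the modulation spaces $M^s_{2,q}$ for $s\geq1/2$ and $2\leq q<\infty$, and that \eqref{LPD} is globally well-posed in $H^s$ for $s\geq1/2$. Their global bounds come from the perturbation determinant of Killip, Visan and Zhang \cite{KVZ}, used with a complex spectral parameter. For NLS and mKdV see \cite{HKV}.

The next question is what these solutions do as $t\to\infty$. They are expected to split into solitons and decaying radiation. The method of Deift and Zhou \cite{DZ}, and its $\db$ version \cite{MM,DM}, confirm this for \emph{generic} data. Borghese, Jenkins and McLaughlin \cite{BJM} proved it for the focusing NLS, with radiation of size $t^{-1/2}$, for generic data with $u_0\in H^1$ and $xu_0\in L^2$. See \cite{CL} for mKdV and \cite{WCF} for multiple eigenvalues. All these works exclude spectral singularities, that is, real zeros of the perturbation determinant. Such zeros occur even for Schwartz data, and infinitely many eigenvalues can accumulate at them \cite{Zh}. Kamvissis \cite{Ka1,Ka2} studied some special cases. The rogue waves of infinite order \cite{BLM,BM} are slowly decaying $L^2$ solutions of NLS which contain no soliton and decay only like $t^{-1/3}$. For the defocusing NLS, which has no solitons, $L^2$ asymptotics without a rate are given in \cite{Ch}. To our knowledge no decay rate has been established for general localized data in the focusing case, even for the cubic NLS in the Schwartz class.

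In this work we remove the spectral assumptions and determine the rate. Let $a(z)$, $z=\xi+i\eta\in\C_+$, be the perturbation determinant of $u_0$ (Definition \ref{Jost}). The conserved quantity $\alpha(\kappa;u)$ of \cite{CLW} is $-\log|a(i\kappa)|$. The zeros $z_j=\xi_j+i\eta_j$ of $a$, listed with multiplicity, are the \emph{eigenvalues}. There is a finite positive measure $\mu$ such that
\begin{equation}\label{fact}
\begin{gathered}
a=Ba_*,\qquad B(z)=\prod_j\frac{z-z_j}{z-\bar z_j},\qquad a_*(z)=\exp\Big(\frac i2\int_\R\frac{d\mu(s)}{s-z}\Big),\\
\|u_0\|_{L^2}^2=\mu(\R)+4\sum_j\eta_j .
\end{gathered}
\end{equation}
Set
\[
A(z)=-\log|a_*(z)|,\qquad \A(\eta)=\sup_{\xi\in\R}A(\xi+i\eta).
\]
The function $\A$ is continuous and nonincreasing, and $0\leq\A(\eta)\leq\mu(\R)/2\eta$. We define $\rho(t)>0$ by
\begin{equation}\label{rho}
t\,\rho(t)^\nu=1+\A(\rho(t)).
\end{equation}
Thus, for every datum,
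\begin{equation}\label{rho2}
t^{-1/\nu}\leq\rho(t)\lesssim t^{-1/(\nu+1)},\qquad t\geq1 .
\end{equation}
For a finite set $Z$ of eigenvalues, $\M_Z$ denotes the family of multisolitons with these eigenvalues and the same multiplicities (Definition \ref{multi}). In particular $\M_\emptyset=\{0\}$.

Our main results are the following.

\begin{thm}\label{thm1}
Let $u$ be a solution of \eqref{4NLS}, or of any other flow \eqref{Lax}, with $u_0\in H^1$ and $xu_0\in L^2$. Let $Z$ be a finite set of eigenvalues. Then for every $t\geq2$ there is $S(t)\in\M_Z$ such that
\begin{equation}\label{main}
\|u(t)-S(t)\|_{L^\infty}\leq C\rho(t)(\log t)^3+2\sum_{z_j\notin Z}\eta_j ,
\end{equation}
where $C$ depends only on $u_0$, $\Omega$ and $Z$.
\end{thm}

If there are finitely many eigenvalues we take all of them, and the last sum disappears. The error is then $O(t^{-1/5}(\log t)^3)$ for \eqref{4NLS}, $O(t^{-1/4}(\log t)^3)$ for mKdV and $O(t^{-1/3}(\log t)^3)$ for NLS. If there are infinitely many, we let $Z$ grow slowly with $t$ and obtain $\|u(t)-S(t)\|_{L^\infty}\to0$.

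The next two theorems show that the rate is sharp up to the logarithm. Let
\[
\Xi=\{\xi\in\R:\ \Omega^{(k)}(\xi)=0\ \text{ for }2\leq k<\nu\}.
\]

\begin{thm}\label{thm2}
In the setting of Theorem \ref{thm1}, suppose that the set $Z$ of all eigenvalues is finite, and that
\begin{equation}\label{hyp}
\sup_{\xi\in\Xi}A(\xi+i\eta)\gtrsim\A(\eta)\qquad\text{for small }\eta>0 .
\end{equation}
Then for large $t$,
\[
\rho(t)\lesssim\inf_{S\in\M_Z}\|u(t)-S\|_{L^\infty}+t^{-1/\nu}\lesssim\rho(t)(\log t)^3 .
\]
\end{thm}

When $\nu=2$ we have $\Xi=\R$, and \eqref{hyp} always holds. So for the cubic NLS, \eqref{rho} gives the rate of each individual solution with finitely many eigenvalues.

\begin{thm}\label{thm3}
For every flow and every $0<\beta\leq1$ there is a Schwartz function $u_0$ without eigenvalues such that the solution with datum $u_0$ satisfies, for large $t$,
\[
t^{-1/(\nu+\beta)}\lesssim\|u(t)\|_{L^\infty}\lesssim t^{-1/(\nu+\beta)}(\log t)^3 .
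\]
\end{thm}

\begin{rem}
Thus smooth, rapidly decreasing, soliton-free data need not decay at the linear rate. Every exponent between the linear one and $1/(\nu+1)$ occurs.
\end{rem}

\begin{rem}
We do not claim that the power of $\log t$ is optimal. For generic data $\A$ is bounded, and \cite{BJM,CL} give more precise information than \eqref{main} for NLS and mKdV. The gain here is that all data in the class are covered, for all flows.
\end{rem}

Even the slowest rate in \eqref{rho2} is fast enough for the Strichartz norms. Global Strichartz bounds for large data are known for the defocusing NLS \cite{PV,IT}. In the focusing case we obtain an exact criterion.

\begin{cor}\label{cor}
Let $u$ be as in Theorem \ref{thm1}, and let $\nu/p+1/q=1/2$ with $2<q\leq\infty$. Then $u\in L^p_tL^q_x(\R\times\R)$ if and only if $u_0$ has no eigenvalues.
\end{cor}

We briefly describe the proof. At a spectral singularity the Riemann--Hilbert problem has unbounded jumps, and we never solve it. We first remove the eigenvalues by Darboux transformations. What must then be controlled is the angle between the left and right Jost solutions at $(t,x)$, which a priori can be as small as $e^{-\A(\eta)}$. We form a Wronskian in $z$ of the Jost solutions at $(0,0)$ and at $(t,x)$. It is divisible by $a_*$, because the transfer matrix between the two points is entire. On the other hand, above the height $\rho(t)\log t$ it is dominated by a term proportional to the derivative of the phase. Comparing the two facts bounds the angle from below by a power of $t$ (Proposition \ref{two}). This use of a Wronskian and of logarithmic derivatives is modelled on the proof of Nevanlinna's second main theorem \cite{Ha}. A maximum principle then removes the power of $t$ away from the stationary points. Finally $u$ is recovered by a contour integral, using a non-analytic extension as in \cite{MM,DM}.

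\medskip
{\bf Notations.} We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\leq CY$. From Section \ref{sec3} on, constants may depend on $u_0$, $\Omega$ and $Z$, but not on $t$, $x$ or $z$. For $v,w\in\C^2$ we set $v\wedge w=v_1w_2-v_2w_1$ and $v^\perp=(-\bar v_2,\bar v_1)$, so that $v\wedge v^\perp=|v|^2$. Matrices carry the operator norm, and $\adj$ is the adjugate. Area measure is $dm$. A prime denotes $\partial_z$, and
\[
\theta(z)=xz+t\Omega(z).
\]

\section{Preliminaries}

\subsection{Definitions}

\begin{defn}
A function $u:\R\to H^1$ is a solution of a flow \eqref{Lax} if there are Schwartz solutions $u_k$ with $u_k(t)\to u(t)$ in $H^1$ for every $t$.
\end{defn}

By \cite{CLW}, every $H^1$ datum generates such a solution of \eqref{4NLS} and \eqref{LPD}. The same is well known for NLS and mKdV. All flows conserve $\int|u|^2$ and $\int(|u_x|^2-|u|^4)$, so every solution is bounded in $H^1$.

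\begin{defn}\label{Jost}
Let $u\in L^2$ and $z\in\C_+$. The Jost matrix $\Psi=(m^-,m^+)$ is the solution of
\begin{equation}\label{ZS}
\Psi_x=(-iz\sigma_3+Q_u)\Psi+iz\Psi\sigma_3
\end{equation}
with $m^-\to(1,0)$ as $x\to-\infty$ and $m^+\to(0,1)$ as $x\to+\infty$. The perturbation determinant is $a(z;u)=m^-\wedge m^+$, which does not depend on $x$.
\end{defn}

Every bounded solution $(m^-,m^+)$ of \eqref{ZS}, with $u\in L^2$ or $u\in L^\infty$, satisfies
\begin{equation}\label{Volt}
\begin{aligned}
\partial_xm_1^-&=um_2^-, & m_2^-(x)&=-\int_{-\infty}^xe^{2iz(x-y)}\bar u\,m_1^-\,dy,\\
\partial_xm_2^+&=-\bar um_1^+, & m_1^+(x)&=-\int_x^\infty e^{2iz(y-x)}u\,m_2^+\,dy .
\end{aligned}
\end{equation}
Replacing $u(x)$ by $\bar u(-x)$ exchanges $m^-$ and $m^+$, with their components swapped.

\begin{defn}\label{multi}
For a finite set $Z$ of eigenvalues let $B_Z$ be the product of the factors in \eqref{fact} with $z_j\in Z$. Then $\M_Z$ is the set of Schwartz functions $S$ with $a(\cdot\,;S)=B_Z$.
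\end{defn}

For a single simple eigenvalue, these are the solitons
\[
2\eta_je^{-2i\xi_jx+i\varphi}\operatorname{sech}(2\eta_j(x-x_0)).
\]
Under the flow they move with velocity $v_j=-\im\Omega(z_j)/\eta_j$.

\subsection{Known results}

\begin{prop}[see \cite{KT1}]\label{direct}
Let $u\in L^2$ and $M=\|u\|_{L^2}^2$. The Jost matrix exists, is holomorphic in $z$, and is continuous in $u$. Its columns never vanish, and
\begin{equation}\label{Jb}
\partial_x|m^-|^2=-4\eta|m_2^-|^2,\qquad|m^\pm|\leq1,\qquad|m_1^--1|,\ |m_2^+-1|\leq\frac M{2\eta}.
\end{equation}
The factorization \eqref{fact} holds, and
\begin{equation}\label{trace}
\int_\R-\log|a(\xi+i\eta)|\,d\xi\leq\frac\pi2M .
\end{equation}
If also $u\in L^1$, then $a(z)\to1$ as $|z|\to\infty$, uniformly in $\C_+$.
\end{prop}

We recall the reason. By \eqref{Volt}, $\|m_2^-\|_{L^2}\leq\|u\|_{L^2}\|m_1^-\|_{L^\infty}/2\eta$. This gives existence by contraction near $-\infty$, and the last bound in \eqref{Jb}. It also follows from \eqref{Volt} that $2\eta(1-a(i\eta))\to M$ as $\eta\to\infty$. Inserting this in the canonical factorization of the bounded function $a$ gives \eqref{fact}, and integrating in $\xi$ gives \eqref{trace}.

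\begin{prop}[Multisolitons, \cite{ZS,Ol,KT2}]\label{Nsol}
For $S\in\M_Z$ the Jost matrix $\Psi_S$ is rational in $z$, has poles only in $\bar Z$, and is unitary on $\R$. It tends to $I$ at infinity, and $S=2i\lim_{z\to\infty}z(\Psi_S)_{12}$. Suppose that near each $z_j\in Z$, of multiplicity $k_j$, a nonvanishing holomorphic function $\tilde c_j$ is given. Then there is $S\in\M_Z$ such that, for all $x$,
\[
\Psi_S(x,z)\begin{bmatrix}1\\-\tilde c_j(z)e^{2izx}\end{bmatrix}=O\big((z-z_j)^{k_j}\big).
\]
\end{prop}

\begin{prop}[Inverse scattering, {\cite[Part I, Ch.~II]{FT}}]\label{inverse}
Let $w$ be bounded and holomorphic in $\C_+$, with Schwartz boundary values. Then there is a Schwartz potential supported in $(-\infty,0]$ for which $m_2^-(0,z)/m_1^-(0,z)=w(z)$ and $\inf_{\C_+}|m_1^-(0,\cdot)|>0$.
\end{prop}

This is the potential with reflection coefficient $w$ and no eigenvalues. It vanishes for $x>0$ because the kernel of its Marchenko equation does.

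\begin{lem}[Landau, {\cite[\S3.9]{Ti}}]\label{Landau}
Let $f$ be holomorphic in $|z-z_0|\leq h$ with $|f|\leq e^k|f(z_0)|\neq0$, where $k\geq2$. Then $f$ has $O(k)$ zeros $w$ in $|z-z_0|\leq h/2$, and
\[
\frac{f'(z)}{f(z)}=\sum_w\frac1{z-w}+O(k/h),\qquad|z-z_0|\leq h/4 .
\]
\end{lem}

\section{Basic Estimates}\label{sec3}

From now on $u$ is a solution as in Theorem \ref{thm1}. Jost solutions are evaluated at $(t,x)$, and the subscript $0$ means evaluation at $(0,0)$. Since $u_0\in L^1$, the eigenvalues form a bounded set.

\begin{lem}\label{half}
Let $H$ be an upper half-disc of radius $\varrho$ with center on $\R$. Let $f\geq0$ be subharmonic in $H$ and tend to $0$ at each point of the diameter. Then on the concentric half-disc of radius $\varrho/2$,
\[
f(z)\lesssim\frac\eta{\varrho^3}\iint_Hf\,dm .
\]
\end{lem}

\begin{proof}
Extended by zero, $f$ is subharmonic in the full disc. So $f\lesssim\varrho^{-2}\iint_Hf$ on the half-disc of radius $3\varrho/4$. At the points in question, the curved boundary of that half-disc has harmonic measure $O(\eta/\varrho)$.
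\end{proof}

\begin{lem}[Transfer matrix]\label{transfer}
For every $(t,x)$ there is an entire matrix function $\T(z)$, unitary on $\R$ and of determinant $1$, such that
\begin{equation}\label{TT}
\T m_0^\pm=e^{\pm i\theta}m^\pm\qquad\text{in }\C_+ .
\end{equation}
In particular $a(\cdot\,;u(t))=a$.
\end{lem}

\begin{proof}
For a Schwartz solution let $\T$ solve both equations in \eqref{Lax} and equal $I$ at $(0,0)$. Since $V\to-i\Omega\sigma_3$ as $|x|\to\infty$, locally uniformly in $t$, the vectors $e^{\mp i\theta}\T m_0^\pm$ have the limits required in Definition \ref{Jost}. This is \eqref{TT}.

Expanding a vector in the basis $m_0^\pm$ gives $\|\T\|\leq2e^{|\im\theta|}/|a|$ in $\C_+$. Moreover $\|\T(\bar z)\|=\|\T(z)\|$, because $\T(\bar z)^*=\adj\T(z)$. By \eqref{trace}, the subharmonic function $\log\|\T\|$ has local area integrals controlled by $\theta$ and the mass. So the matrices belonging to the approximations $u_k$ form a normal family, and we pass to the limit.
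\end{proof}

\begin{lem}\label{init}
We have $|m_0^\pm|\gtrsim1$ in $\C_+$, and $\int_\R\big(1-|m_0^\pm(\xi+i\eta)|^2\big)d\xi\lesssim\eta$.
\end{lem}

\begin{proof}
It suffices to treat $m^-$, at $t=0$. Let $K=\int|x||u_0|^2$. The mass of $u_0$ on $(-\infty,-K/\eta)$ is at most $\eta$. Applying \eqref{Jb} to this part of $u_0$ gives $|m^-(-K/\eta)|\geq1/2$. Since $\partial_x|m^-|^2\geq-4\eta|m^-|^2$, we get $|m_0^-|\geq e^{-2K}/2$.

Next, $m_1^-(y,\cdot)$ is the perturbation determinant of $u_0\mathbf 1_{(-\infty,y)}$, and $|m_2^-|^2\leq1-|m_1^-|^2\leq-2\log|m_1^-|$. By \eqref{Jb} and \eqref{trace},
\[
\int_\R(1-|m_0^-|^2)\,d\xi=4\eta\int_{-\infty}^0\int_\R|m_2^-|^2\,d\xi\,dy\leq4\pi\eta\int_{-\infty}^0\int_{-\infty}^y|u_0|^2\leq4\pi K\eta .\qedhere
\]
\end{proof}

We now remove the eigenvalues. This is the Darboux transformation, written as Potapov's extraction of Blaschke factors \cite{Po}. The function $r$ below is the radiation.

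\begin{prop}[Removal of the eigenvalues]\label{strip}
Fix $Z$. There are a function $r(t,x)$ and a factorization $\Psi=\Theta_1\Theta\Phi$, $\Phi=(\phi^-,\phi^+)$, into matrices holomorphic in $\C_+$, with the following properties.
\begin{itemize}
\item[\rm(i)] $\det\Theta_1=B/B_Z$ and $\det\Theta=B_Z$. The matrix $\Theta$ is rational with poles in $\bar Z$, contractive in $\C_+$ and unitary on $\R$, and $\Theta(\infty)=I$. With $s=2i\lim_{z\to\infty}z\Theta_{12}$,
\[
|u-r-s|\leq2\sum_{z_j\notin Z}\eta_j .
\]
\item[\rm(ii)] $\Phi$ solves \eqref{ZS} with potential $r$. We have $\det\Phi=a_*$, $|\phi^\pm|\leq1$ and $\Phi=I+O(1/\eta)$. The function $r$ is bounded and $\frac12$-H\"older in $x$, uniformly in $t$.
\item[\rm(iii)] There is an entire matrix $T$, unitary on $\R$ and of determinant $1$, with $T\phi_0^\pm=e^{\pm i\theta}\phi^\pm$.
\item[\rm(iv)] $|\phi_0^\pm|\gtrsim1$ in $\C_+$, $|\phi_0^\pm|=1$ a.e.\ on $\R$, and $\iint_{\C_+}|(\phi_0^\pm)'|^2dm\lesssim1$.
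\end{itemize}
\end{prop}

\begin{proof}
We describe one step. At an eigenvalue $z_1$ the matrix $\Psi(z_1)$ has rank one. Let $\Pi(t,x)$ be the orthogonal projection onto the orthogonal complement of its range, and set
\[
b=I-\Pi+\frac{z-z_1}{z-\bar z_1}\Pi,\qquad\Psi_1=b^{-1}\Psi,\qquad\T_1=b^{-1}\T b_0 .
\]
Then $\Psi_1$ is holomorphic and bounded in $\C_+$. Its columns have norm at most $1$ by the maximum principle, since $b$ is unitary on $\R$. They are at least as long as those of $\Psi$, since $b$ is a contraction in $\C_+$. By \eqref{TT}, $\T(z_1)$ maps the range of $\Psi_0(z_1)$ onto that of $\Psi(z_1)$. So $\T_1$ has no pole at $z_1$, and by the symmetry $\T_1(\bar z)^*=\adj\T_1(z)$ it has none at $\bar z_1$.

With $L(z)=-iz\sigma_3+Q_u$, equation \eqref{ZS} gives
\[
\Pi_x=(I-\Pi)L(\bar z_1)\Pi-\Pi L(z_1)(I-\Pi),\qquad b^{-1}Lb-b^{-1}b_x=L-2\eta_1[\sigma_3,\Pi].
\]
Hence $\Psi_1$ solves \eqref{ZS} with potential $u-4\eta_1\Pi_{12}$. Note that $|4\eta_1\Pi_{12}|\leq2\eta_1$ and $\|\Pi_x\|\lesssim|z_1|+\|u\|_{L^\infty}$.

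The step can be repeated. We first remove the eigenvalues outside $Z$. Since $\sum\eta_j<\infty$ and $\|b-I\|\leq2\eta_1/\eta$, the potentials converge uniformly and the products of the factors $b$ converge locally uniformly, to a matrix $\Theta_1$. The matrices $\Psi_k$ converge by Vitali's theorem. The matrices $\T_k$ are a normal family, as in Lemma \ref{transfer}, and converge too. We then remove the finitely many eigenvalues in $Z$, and let $\Theta$ be the product of those factors. This gives (i) and (iii).

The difference $u-r$ is bounded and Lipschitz in $x$, uniformly in $t$, and $u$ is bounded in $H^1$. Also $\Psi=I+O(1/\eta)$ by \eqref{Volt} and \eqref{Jb}, and $\Theta_1\Theta=I+O(1/\eta)$. This gives (ii).

Since $|m_0^\pm|\leq|\phi_0^\pm|\leq1$, Lemma \ref{init} holds for $\phi_0^\pm$. Fatou's lemma gives $|\phi_0^\pm|=1$ a.e. The function $1-|\phi_0^\pm|^2\geq0$ has Laplacian $-4|(\phi_0^\pm)'|^2$ and dominates the corresponding Green potential. Integrating over the line at height $\eta$ gives
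\[
\iint_{\C_+}\min(\eta,\im w)\,|(\phi_0^\pm)'(w)|^2\,dm(w)\lesssim\eta .
\]
Divide by $\eta$ and let $\eta\to0$.
\end{proof}

By (iii), every $\be\in\C^2$ satisfies
\begin{equation}\label{expand}
a_*T\be=(\be\wedge\phi_0^+)\,e^{-i\theta}\phi^-+(\phi_0^-\wedge\be)\,e^{i\theta}\phi^+ .
\end{equation}
Let $H$ be a half-disc as in Lemma \ref{half}. The value of $A$ at height $2\varrho$ is the Poisson integral of its values on any lower line. Hence $\iint_HA\,dm\lesssim\varrho^2\A(\varrho)$. So \eqref{expand} and Lemma \ref{half} give, on the half-disc of radius $\varrho/2$,
\begin{align}
\log\|T(z)\|&\lesssim\frac\eta\varrho\Big(1+\A(\varrho)+\sup_H|\im\theta|\Big),\label{T1}\\
\log^+\|e^{\pm i\theta}T(z)\|&\lesssim1+\A(\varrho)\qquad\text{if }\pm\im\theta\geq0\text{ on }H.\label{T2}
\end{align}

For the rest of the paper $t$ is large. We use three scales,
\[
h=\rho(t)\log t,\qquad\ell=h\log t,\qquad R=\ell\log t=\rho(t)(\log t)^3 .
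\]
By \eqref{rho} and \eqref{rho2},
\begin{equation}\label{scales}
t^{-1/2}\leq h\leq R\leq1,\qquad\A(h)\lesssim t^{1/2},\qquad th^\nu\geq(\log t)^2(1+\A(h)).
\end{equation}
Let $d(\xi)$ be the distance from $\xi$ to the set of real parts of the zeros of $\theta'$. This set has at most $n-1$ points.

\begin{lem}[Phase estimates]\label{phase}
Let $\xi\in\R$ and $\Lambda=\max_{|z-\xi|\leq4}|\theta'(z)|$.
\begin{itemize}
\item[\rm(i)] $\Lambda\gtrsim t$. If $|z-\xi|\leq3h$ and $z$ is at distance $\gtrsim h$ from the zeros of $\theta'$, then $|\theta'(z)|\gtrsim\max\{th^{\nu-1},h^{n-1}\Lambda\}$.
\item[\rm(ii)] If $d(\xi)\geq\ell/2$, $0\leq\eta\leq8h$, and $\pm$ is the sign of $\theta'(\xi)$, then
\[
|\theta'(\xi)|\gtrsim(1+\A(h))\frac{d(\xi)}{h^2},\qquad\pm\im\theta(\xi+i\eta)\geq\frac12\eta|\theta'(\xi)| .
\]
\end{itemize}
\end{lem}

\begin{proof}
Let $P(\varrho)=\max_{|z-\xi|\leq\varrho}|\theta'|$. By the definition of $\nu$, $\max_{2\leq k\leq\nu}|\Omega^{(k)}(\xi)|\gtrsim1$ uniformly in $\xi$. So Cauchy's estimates give $P(\varrho)\gtrsim t\min(\varrho,\varrho^{\nu-1})$. Factoring $\theta'$ shows that $|\theta'(z)|\gtrsim P(\varrho)$ whenever $|z-\xi|\lesssim\varrho$ and $z$ is at distance $\gtrsim\varrho$ from its zeros. Also $P(h)\gtrsim h^{n-1}P(4)$. This proves (i).

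Taking $z=\xi$ and $\varrho=d(\xi)$ gives $|\theta'(\xi)|\gtrsim th^{\nu-2}d(\xi)$, and we apply \eqref{scales}. Finally $\theta'(\xi+i\eta)/\theta'(\xi)=1+O(h/\ell)$, and integrating in $\eta$ gives the last claim.
\end{proof}

\section{Decay of the radiation}

Fix $x$ and define
\[
D(z)=\log\frac{|\phi^-(z)|\,|\phi^+(z)|}{|a_*(z)|}.
\]
This function is subharmonic in $\C_+$, and $0\leq D\leq A$. The number $e^{-D}$ is the sine of the angle between $\phi^-$ and $\phi^+$.

\subsection{The two-point estimate}

\begin{prop}\label{two}
On the line $\eta=2h$ we have
\[
|\phi^-|\,|\phi^+|\,|\phi_0^-|\,|\phi_0^+|\lesssim h^{-n}|a_*| .
\]
Consequently $D\lesssim\log t$ on this line.
\end{prop}

\begin{proof}
Fix $z_0=\xi_0+2ih$. Choose unit vectors $\be,\bff$ such that $|\be\wedge\phi_0^\pm|\geq\frac12|\phi_0^\pm|$ and $|\bff\wedge\phi^\pm|\geq\frac12|\phi^\pm|$ at $z_0$. Set
\[
p=(\be\wedge\phi_0^+)(\bff\wedge\phi^-),\qquad q=(\phi_0^-\wedge\be)(\bff\wedge\phi^+),\qquad F=e^{i\theta}\,\bff\wedge T\be .
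\]
Then $p,q$ are holomorphic and bounded by $1$ in $\C_+$, and $F$ is entire. By \eqref{expand}, $p+e^{2i\theta}q=a_*F$. It suffices to show that $|pq|\lesssim h^{-n}|a_*|$ at $z_0$. We estimate
\[
W=p'q-pq'-2i\theta'pq
\]
from above and from below. Let $\Lambda$ be as in Lemma \ref{phase}, with center $\xi_0$.

{\bf Step 1.} {\it Upper bound.} The expression $W$ is unchanged when $e^{2i\theta}q$ is added to $p$. Therefore
\begin{equation}\label{div}
\frac W{a_*}=F'q-Fq'+\Big(\frac{a_*'}{a_*}-2i\theta'\Big)Fq .
\end{equation}
Let $\eta_0=1/\Lambda$, so that $\eta_0\lesssim1/t\ll h$. By \eqref{T1} with $\varrho=4$, we have $|F|\lesssim1$ for $|\xi-\xi_0|\leq3/2$ and $0<\eta\leq2\eta_0$. On the segment $\eta=\eta_0$, $|\xi-\xi_0|\leq1$, Cauchy's estimates give $|F'|+|q'|\lesssim\Lambda$. By \eqref{fact}, $|a_*'/a_*|\leq A/\eta$. So on this segment \eqref{div} yields
\[
|W/a_*|\lesssim\Lambda(1+A)\leq\Lambda|1-\log a_*| .
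\]
In the half-disc of radius $1$ standing on this segment, the definition of $W$ gives $|W|\lesssim\Lambda+1/\eta\lesssim\Lambda$. Hence, for $C$ large, the subharmonic function
\[
\log^+\frac{|W|}{C\Lambda\,|a_*|\,|1-\log a_*|}
\]
vanishes on the segment and is at most $A$ in the half-disc. By Lemma \ref{half} and \eqref{trace} it is $O(1)$ on the concentric half-disc of radius $1/2$. Since $|\log a_*|\lesssim1/\eta$, we obtain
\begin{equation}\label{Wup}
|W|\lesssim\Lambda h^{-1}|a_*|,\qquad|z-z_0|\leq h .
\end{equation}

{\bf Step 2.} {\it Lower bound on a circle.} Each of $|\phi^\pm|$, $|\phi_0^\pm|$ is at least $|a_*|$. So $|p(z_0)|,|q(z_0)|\geq e^{-k}$ with $k=2+2\A(h)$, and Lemma \ref{Landau} applies to $p$ and $q$. Let $w$ run over their $O(k)$ zeros in $|z-z_0|\leq h/2$.

From the interval $(h/8,h/4)$ delete the radii $\sigma$ within $ch/k$ of some $|w-z_0|$. Delete also those within $ch$ of the distance from $z_0$ to a zero of $\theta'$. If $c$ is small, half of the interval remains. The integral of $\sum_w\big|\sigma-|w-z_0|\big|^{-1}$ over the remaining set is $O(k\log k)$, and $\log k\lesssim\log t$. So there is a remaining radius $\sigma$ such that
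\[
\Big|\frac{p'}p\Big|+\Big|\frac{q'}q\Big|\lesssim\frac{(1+\A(h))\log t}h\qquad\text{on }|z-z_0|=\sigma .
\]
On this circle, Lemma \ref{phase}(i) and \eqref{scales} give
\[
|\theta'|\gtrsim th^{\nu-1}\geq\frac{(1+\A(h))(\log t)^2}h .
\]
Thus $\theta'$ dominates in $W=pq\,(p'/p-q'/q-2i\theta')$, and
\[
|W|\geq|\theta'|\,|pq|\gtrsim\Lambda h^{n-1}|pq|\qquad\text{on }|z-z_0|=\sigma .
\]

Together with \eqref{Wup} this gives $|pq/a_*|\lesssim h^{-n}$ on the circle. Since $a_*$ has no zeros, the same bound holds at $z_0$ by the maximum principle. The bound on $D$ follows from Proposition \ref{strip}(iv) and \eqref{scales}.
\end{proof}

\subsection{Bounds away from the stationary points}

Near the real axis we need a substitute for $D$. For $d(\xi)\geq\ell$ and $0<\eta\leq4h$ let $\pm$ be the sign of $\theta'(\xi)$, and set
\[
E(z)=\log^+\big(\|e^{\pm i\theta}T\|\,|\phi^\pm|\big).
\]
On each component of this region $E$ is subharmonic and tends to $0$ on the real axis. By \eqref{T2} with $\varrho=8h$ and Lemma \ref{phase}(ii), $E\lesssim t^{1/2}$. The same lemma gives $h|\theta'(\xi)|\geq\A(h)$, and so
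\begin{equation}\label{small}
|e^{\pm2i\theta}/a_*|\leq e^{-h|\theta'(\xi)|},\qquad2h\leq\eta\leq4h .
\end{equation}
At these heights \eqref{expand} shows that $\|e^{\pm i\theta}T\||\phi^\pm|$ differs from $|\phi_0^\pm|e^D$ by at most $1$. Hence
\begin{equation}\label{ED}
|E-D|\lesssim1,\qquad d(\xi)\geq\ell,\quad2h\leq\eta\leq4h .
\end{equation}

\begin{prop}\label{outer}
We have $D\lesssim1$ if $\eta\geq2h$ and $\max\{d(\xi),\eta\}\geq R/2$. We have $E\lesssim1$ if $0<\eta\leq4h$ and $d(\xi)\geq R$.
\end{prop}

\begin{proof}
Let $d(\xi)\geq2\ell$, and consider the rectangle $(\xi-\ell,\xi+\ell)\times(0,4h)$. Seen from its vertical middle line, the two short sides have harmonic measure $O(e^{-\pi\ell/4h})=O(t^{-\pi/4})$. Since $E\lesssim t^{1/2}$, the maximum principle gives
\begin{equation}\label{rect}
E(\xi+i\eta)\leq\frac\eta{4h}\max_{|\zeta-\xi|\leq\ell}E(\zeta+4ih)+1 .
\end{equation}

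Let $G(y)=\sup\{D(\xi+2ih):d(\xi)\geq y\}$. By Proposition \ref{two}, $G(0)\lesssim\log t$. In $\eta\geq2h$ the bounded subharmonic function $D$ is at most the Poisson integral of its values on the line $\eta=2h$. So for $d(\zeta)\geq y+\ell$,
\[
D(\zeta+4ih)\leq G(y)+C\frac h\ell G(0)\leq G(y)+C .
\]
We insert this in \eqref{rect} with $\eta=2h$ and use \eqref{ED} twice. The result is
\[
G(y+2\ell)\leq\tfrac12G(y)+C,\qquad y\geq0 .
\]
By iteration,
\begin{equation}\label{geo}
D(\zeta+2ih)\lesssim1+2^{-d(\zeta)/2\ell}\log t .
\end{equation}

Now let $\eta\geq2h$ and $\max\{d(\xi),\eta\}\geq R/2$, and use the Poisson integral once more. Where $d(\zeta)\geq R/4$, the right side of \eqref{geo} is $O(1)$. Where $d(\zeta)<R/4$, the Poisson kernel is $O(1/R)$, and the right side of \eqref{geo} has integral $O(R+\ell\log t)=O(R)$. Thus $D\lesssim1$. The bound on $E$ follows from this, \eqref{ED} and \eqref{rect}.
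\end{proof}

\subsection{Recovering the potential}

\begin{prop}\label{decay}
For large $t$ we have $\|r(t)\|_{L^\infty}\lesssim R$.
\end{prop}

\begin{proof}
Let $N=\Phi\sigma_3\Phi^{-1}$. Then $\|N\|\lesssim e^D$ and $N_{12}=-2\phi_1^-\phi_1^+/a_*$. We evaluate at the point $z=it$. By \eqref{Volt} and Proposition \ref{strip}(ii),
\begin{equation}\label{rec}
tN_{12}(it)=2t\int_x^\infty e^{-2t(y-x)}r(t,y)\,dy+O(t^{-1})=r(t,x)+O(t^{-1/2}).
\end{equation}
We shall estimate the left side by Cauchy's formula in
\[
U=\{z\in\C:\max\{d(\xi),|\eta|\}>R\}.
\]
This is the complement of at most $n-1$ squares, so $\partial U$ has length $O(R)$.

{\bf Step 1.} {\it Extension across the real axis.} We modify $N$ where $d(\xi)\geq R$ and $0<\eta<4h$. Consider a component on which $\theta'(\xi)>0$. Set
\[
\be(z)=-\frac{(\phi_0^+)^\perp}{|\phi_0^+|^2},\qquad\text{so that}\qquad\be\wedge\phi_0^+=1,\quad|\be|\lesssim1 .
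\]
Let $\chi(\eta)$ be a smooth cutoff, equal to $1$ for $\eta\leq2h$ and to $0$ for $\eta\geq4h$, with derivative $O(1/h)$. Define
\[
\tilde\phi=\frac{\phi^-}{a_*}+\chi\,\frac{\phi_0^-\wedge\be}{a_*}\,e^{2i\theta}\phi^+,\qquad\tilde N=(\tilde\phi,\phi^+)\,\sigma_3\,(\tilde\phi,\phi^+)^{-1}.
\]
Since $\tilde\phi\wedge\phi^+=1$, the entries of $\tilde N$ are bilinear in $\tilde\phi$ and $\phi^+$. For $\eta\geq4h$ we have $\tilde N=N$. For $2h\leq\eta\leq4h$ we have $\|\tilde N\|\lesssim e^D$, by \eqref{small}. For $\eta\leq2h$, \eqref{expand} gives $\tilde\phi=e^{i\theta}T\be$, and so $\|\tilde N\|\lesssim e^E$.

At almost every real point, $\be$ and $\phi_0^+$ are orthonormal and $T$ is unitary. So the boundary values of $\tilde N$ are Hermitian.

Differentiating $\be\wedge\phi_0^+=1$ shows that $\db\be=\lambda\phi_0^+$ for a scalar $\lambda$, and $|\lambda|\lesssim|(\phi_0^+)'|$. Hence $\db(\phi_0^-\wedge\be)=\lambda a_*$, which cancels the denominator in $\tilde\phi$. By Lemma \ref{phase}(ii) and \eqref{small},
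\begin{equation}\label{dbar}
\|\db\tilde N\|\lesssim\big(|(\phi_0^-)'|+|(\phi_0^+)'|\big)e^{-\eta|\theta'(\xi)|}+h^{-1}e^{-h|\theta'(\xi)|}.
\end{equation}
On a component where $\theta'(\xi)<0$ we exchange the roles of the two columns. That is, we keep $\phi^-$, take $\be=(\phi_0^-)^\perp/|\phi_0^-|^2$, and interpolate between $\phi^+/a_*$ and $e^{-i\theta}T\be$. The same conclusions hold. In the rest of $\bar U\cap\C_+$ we set $\tilde N=N$.

{\bf Step 2.} {\it Cauchy's formula.} Define $f(z)=\tilde N_{12}(z)$ for $\eta>0$, and $f(z)=\overline{\tilde N_{21}(\bar z)}$ for $\eta<0$. By Proposition \ref{outer}, $f=O(1)$ on $\bar U$. Also $f=O(1/|\eta|)$ for large $|\eta|$. The boundary values of $f$ from the two sides of $\R$ agree almost everywhere. We apply the Cauchy--Pompeiu formula in the bounded parts of $U\cap\{|\eta|>\delta\}$. The contour at infinity contributes nothing, and the integrals over $\eta=\pm\delta$ cancel as $\delta\to0$. Thus
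\[
t|N_{12}(it)|\lesssim R+\iint_U|\db f|\,\frac t{|z-it|}\,dm .
\]
The integrand is supported in $|\eta|\leq4h$, $d(\xi)\geq R$, where $|\theta'(\xi)|\gtrsim d(\xi)/h^2$. By Cauchy--Schwarz and Proposition \ref{strip}(iv), the first term of \eqref{dbar} contributes at most a constant times
\[
\Big(\int_{d(\xi)\geq R}\frac{h^2}{d(\xi)}\,\frac{t^2}{t^2+\xi^2}\,d\xi\Big)^{1/2}\lesssim h(\log t)^{1/2}.
\]
The second term contributes $O\big(\int e^{-cd(\xi)/h}d\xi\big)=O(h)$. So $t|N_{12}(it)|\lesssim R$, and \eqref{rec} completes the proof.
\end{proof}

\section{Soliton resolution}

\subsection{The upper bound}

\noindent{\bf Proof of Theorem \ref{thm1}.}
For bounded $t$ there is nothing to prove, since $u$ and the elements of $\M_Z$ are uniformly bounded. Let $t$ be large. By Propositions \ref{strip}(i) and \ref{decay}, it suffices to find $S\in\M_Z$ with $|s-S|\lesssim R$ for all $x$.

{\bf Step 1.} {\it Choice of $S$.} Fix small disjoint closed discs $\Delta_j\subset\C_+$ centered at the distinct points $z_j$ of $Z$ and containing no other eigenvalue. Let $k_j$ be the multiplicity of $z_j$, and let $\equiv$ denote equality modulo $(z-z_j)^{k_j}$.

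The vectors $m_0^\pm$ do not vanish, and $m_0^-\wedge m_0^+\equiv0$. So, if $\Delta_j$ is small, there is a nonvanishing holomorphic function $c_j$ on $\Delta_j$ with $m_0^-\equiv c_jm_0^+$. We apply $\T$ and use that $\Theta_1$ is invertible on $\Delta_j$. This gives
\begin{equation}\label{norming}
\Theta\Phi\begin{bmatrix}1\\-\omega_0\end{bmatrix}\equiv0,\qquad\omega_0=c_je^{2i\theta}.
\end{equation}
By \eqref{Volt} and Proposition \ref{decay}, on $\Delta_j$ we have
\begin{equation}\label{diagonal}
|\phi_2^-|+|\phi_1^+|\lesssim R,\qquad|\partial_x\phi_1^-|+|\partial_x\phi_2^+|\lesssim R^2,\qquad|\phi_1^-|,\,|\phi_2^+|\gtrsim1 .
\end{equation}
The last bound follows from the first one and $\det\Phi=a_*$. Let $S$ be given by Proposition \ref{Nsol} with
\[
\tilde c_j(z)=c_j(z)\,e^{2it\Omega(z)}\,\frac{\phi_2^+(t,v_jt,z)}{\phi_1^-(t,v_jt,z)},
\]
and write $\omega=\tilde c_je^{2izx}$.

{\bf Step 2.} We claim that for each $x$ there is a holomorphic matrix $J$ on $\Delta_j$ with
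\begin{equation}\label{J}
J=I+O(R),\qquad\Theta J\begin{bmatrix}1\\-\omega\end{bmatrix}\equiv0 .
\end{equation}
If $|x-v_jt|\leq1/R$, take
\[
J=\Phi(t,x,z)\diag\big(\phi_1^-(t,v_jt,z),\ \phi_2^+(t,v_jt,z)\big)^{-1}
\]
and use \eqref{norming} and \eqref{diagonal}.

Suppose that $x-v_jt>1/R$. We have $|e^{2i\theta(z_j)}|=e^{-2\eta_j(x-v_jt)}$, and $1/R\geq t^{1/(\nu+2)}$. So the Taylor polynomials $P_0,P$ of $\omega_0,\omega$ at $z_j$, of degree less than $k_j$, are $O(R)$ on $\Delta_j$. By \eqref{diagonal}, $\Phi\,(1,-P_0)^T$ is a nonvanishing multiple of $(1,y)^T$ with $y=O(R)$. Then
\[
J=\begin{bmatrix}1&0\\y+P&1\end{bmatrix}
\]
satisfies \eqref{J}. If $x-v_jt<-1/R$, we argue in the same way with $1/\omega_0$, $1/\omega$ and an upper triangular matrix.

{\bf Step 3.} Multiply $\Theta J$ and $\Psi_S$ on the right by $\left[\begin{smallmatrix}1&0\\-\omega&1\end{smallmatrix}\right]$. Each product is a holomorphic matrix times $\diag((z-z_j)^{k_j},1)$. For $\Psi_S$ that holomorphic matrix is invertible, since $\det\Psi_S=B_Z$. Hence $\Theta J\Psi_S^{-1}$ is holomorphic in $\Delta_j$.

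Let $\mathcal E=\Theta\Psi_S^{-1}$. On $\partial\Delta_j$ the matrices $\Theta$ and $\Psi_S^{-1}$ are $O(1)$, so $\mathcal E=\Theta J\Psi_S^{-1}+O(R)$ there. Therefore the residue of $\mathcal E$ at $z_j$ is $O(R)$. The matrix $\mathcal E$ is rational with poles in $Z\cup\bar Z$, is unitary on $\R$, and has determinant $1$. So $\mathcal E(\bar z)^*=\adj\mathcal E(z)$, and its residue at $\bar z_j$ is also $O(R)$. Finally
\[
s-S=2i\lim_{z\to\infty}z\,\mathcal E_{12}(z),
\]
and this limit is the $(1,2)$ entry of the sum of all the residues. Thus $|s-S|\lesssim R$. $\hfill\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{cor}.}
Suppose that there are no eigenvalues. Since $p(1-2/q)=2\nu$, conservation of mass, \eqref{main} and \eqref{rho2} give
\[
\|u(t)\|_{L^q}^p\lesssim\|u(t)\|_{L^\infty}^{2\nu}\lesssim t^{-2\nu/(\nu+1)}(\log t)^{6\nu},\qquad t\geq2 .
\]
This is integrable. For negative times replace $\Omega$ by $-\Omega$, and for bounded times use the $H^1$ bound.

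Conversely, let $z_1$ be an eigenvalue. At each time the first equation in \eqref{Lax} has a nonzero bounded solution $\psi$ for $z=z_1$. Integrating it as in \eqref{Volt} gives
\[
\|\psi_1\|_{L^\infty}\leq\eta_1^{-1}\|u(t)\|_{L^\infty}\|\psi_2\|_{L^\infty},
\]
and the same with $\psi_1,\psi_2$ exchanged. So $\|u(t)\|_{L^\infty}\geq\eta_1$. With the $H^1$ bound this yields $\|u(t)\|_{L^q}\gtrsim1$ for all $t$. $\hfill\Box$

\subsection{Lower bounds}

\noindent{\bf Proof of Theorem \ref{thm2}.}
Only the first inequality remains. Let $S\in\M_Z$ and $\delta=\|u(t)-S\|_{L^\infty}$. Fix $\eta_Z>0$ smaller than all the $\eta_j$. For $\eta\leq\eta_Z$ the matrices $\Psi_S^{\pm1}$ and $\Theta^{\pm1}$ are $O(1)$, uniformly in $S$.

{\bf Step 1.} We show that there are constants $C_1,C_2$ such that, for all $x$,
\begin{equation}\label{cone}
D(z)\leq C_2\qquad\text{if }C_1\delta<\eta\leq\eta_Z .
\end{equation}
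The vector $w^-=\Psi_S^{-1}m^-$ solves $w^-_x=(\diag(0,2iz)+O(\delta))w^-$. If $\eta>C_1\delta$, the cone $|w_2|\leq\frac12|w_1|$ is invariant for increasing $x$. It contains $w^-$ near $-\infty$, where $w_2^-\to0$ and $|w^-|\gtrsim1$. So it contains $w^-$ for all $x$. Likewise $w^+=\Psi_S^{-1}m^+$ lies in the cone $|w_1|\leq\frac12|w_2|$. Hence $|w^-||w^+|\lesssim|w^-\wedge w^+|$. Since $\phi^\pm=\Theta^{-1}\Psi_Sw^\pm$, this gives \eqref{cone}.

{\bf Step 2.} Write $\rho=\rho(t)$ and $L=\A(\rho)$, so that $t\rho^\nu=1+L$. If $L$ is at most a constant $L_0$, to be fixed below, then $\rho\lesssim t^{-1/\nu}$ and we are done. So let $L>L_0$, and let $0<\sigma<1/2$.

By \eqref{hyp} there is $z=\xi+i\sigma\rho$ with $\xi\in\Xi$ and $A(z)\geq c_0\A(\sigma\rho)\geq c_0L$. Here $c_0$ does not depend on $\sigma$. If $c_0L_0\geq1$, then $\xi$ lies in a fixed bounded set, because $|a_*|\geq|a|$ and $a\to1$ at infinity.

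Take $x=-t\Omega'(\xi)$. Then the derivatives of $\theta$ of orders $1,\dots,\nu-1$ vanish at $\xi$. So $|\im\theta|\lesssim t\rho^\nu=1+L$ within distance $\rho$ of $\xi$. By \eqref{T1},
\[
\log\|T(z)\|\leq C\sigma(1+L).
\]
Since $\|T^{-1}\|=\|T\|$, Proposition \ref{strip}(iii) and (iv) give $|\phi^-||\phi^+|\gtrsim\|T\|^{-2}$. Therefore
\[
D(z)\geq c_0L-2C\sigma(1+L)-C .
\]
Fix $\sigma$ small and then $L_0$ large, so that the right side exceeds $C_2$. For large $t$ we have $\sigma\rho\leq\eta_Z$, and \eqref{cone} forces $\sigma\rho\leq C_1\delta$. $\hfill\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{thm3}.}
Pick $\xi_*\in\Xi$. With $\zeta=z-\xi_*$ and principal branches, set
\[
g=(i/\zeta)^\beta+(i/\zeta)^{\beta/2},\qquad w_+=\exp\big(1-(1-i\zeta)^{1/2}\big),
\]
\[
F=e^{-w_+^2g},\qquad w_-=\frac{1-F}{w_+}.
\]
In the closed upper half-plane, $\re g\gtrsim|\zeta|^{-\beta/2}$ and $w_+^2g=g+O(1)$. So $F$ is bounded, has no zeros in $\C_+$, and is smooth up to $\R$, with a zero of infinite order at $\xi_*$. At infinity $w_+$ and $w_-=w_+g\,(1+o(1))$ decrease rapidly, together with all their derivatives. Thus both satisfy the hypothesis of Proposition \ref{inverse}.

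By that proposition and its reflected version, there are Schwartz potentials $u_-$ and $u_+$, supported in $(-\infty,0]$ and $[0,\infty)$, such that $u_0=u_-+u_+$ has
\[
m^-(0,z)=a_-(z)\,(1,w_-(z)),\qquad m^+(0,z)=a_+(z)\,(w_+(z),1),
\]
with $1\geq|a_\pm|\gtrsim1$. Its perturbation determinant is
\[
a=a_-a_+(1-w_-w_+)=a_-a_+F .
\]
So $u_0$ has no eigenvalues, and $A=\re g+O(1)$. For small $\eta$, both $\A(\eta)$ and $A(\xi_*+i\eta)$ are comparable to $\eta^{-\beta}$. Hence \eqref{hyp} holds, and $\rho(t)$ is comparable to $t^{-1/(\nu+\beta)}$ by \eqref{rho}. This is much larger than $t^{-1/\nu}$, and Theorem \ref{thm2} with $Z=\emptyset$ gives the result. $\hfill\Box$

\end{document}
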